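\documentclass[a4paper,11pt]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\vbl}{\textnormal{vbl}}
\newcommand{\gap}{\textnormal{gap}}
\newcommand{\Ack}{\textnormal{Ack}}
\newcommand{\Sel}{\textnormal{Sel}}
\newcommand{\poly}{\textnormal{poly}}
\newcommand{\cP}{\ensuremath{\mathsf{P}}}
\newcommand{\cNP}{\ensuremath{\mathsf{NP}}}
\newcommand{\cPP}{\ensuremath{\mathsf{PP}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Deciding Whether There Are Many Solutions: Majority-SAT Turns Hard at Inverse Ackermann Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Majority-SAT asks whether at least half of all assignments satisfy a given CNF formula.
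The problem is \cPP-complete, but Akmal and Williams showed that it is in \cP\ for every constant clause width.
We determine the width at which it turns hard.
For formulas on $n$ variables it is in \cP\ up to width $\alpha(n)-1$ and \cPP-complete at width $\alpha(n)+1$, where $\alpha$ is the inverse Ackermann function.
Unless $\cP=\cPP$, it has no fixed-parameter algorithm with a primitive recursive dependence on the width.
For fixed width $k\geq 3$ and thresholds with $b$ bits, we show under the same assumption that the optimal dependence on $b$ is $A_k(\Theta(b))$, where $A_k$ is the $k$th level of the Ackermann hierarchy. For 3-CNF formulas this is a tower of height $\Theta(b)$.
We also prove corresponding unconditional upper and lower bounds on the gaps in the set of satisfaction probabilities of $k$-CNF formulas.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Many algorithms for satisfiability become fast under the promise that a large fraction of the assignments are solutions.
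Here we consider the problem of checking such a promise: given a CNF formula $F$ and a threshold $p$, is the probability $\Pr[F]$ that a uniformly random assignment satisfies $F$ at least $p$?
The case $p=1/2$ is called \emph{Majority-SAT}.
It is the canonical complete problem for the class \cPP~\cite{gill,simon} and a common starting point for hardness proofs in probabilistic planning and inference, see for instance~\cite{littman}.

Our approach comes from the sampling algorithm of Cardinal, Nummenpalo and Welzl~\cite{cnw} for 2-CNF formulas with many solutions.
It rests on a dichotomy for a maximal set of variable disjoint clauses.
If the set is large, few assignments satisfy it. If it is small, its variables hit every clause and one can branch on them.
They refine this by growing the clauses into monotone stars, where a star with $i$ leaves is satisfied with probability $(2^i+1)/2^{i+1}$.
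We use the dichotomy to design algorithms, and we use the stars to build formulas showing that these algorithms are essentially optimal.

We begin with an account of what is known about the problem for narrow clauses.

\subsection{Background and previous work on threshold counting}

Hirsch~\cite{hirsch} showed that a solution of a $k$-CNF formula can be found quickly and deterministically if there are many of them.
Trevisan~\cite{trevisan} applied the dichotomy above recursively to approximate $\Pr[F]$ up to an additive error.
On its own, an approximation does not decide whether $\Pr[F]\geq p$, because $\Pr[F]$ may be very close to $p$.

Akmal and Williams~\cite{aw} proved that for every constant $k$ and every constant rational $p$ the exact question can nevertheless be decided in linear time on formulas of width at most $k$.
Their algorithm replaces large sunflowers of clauses by their cores and shows that the resulting error is too small to carry the probability across $p$.
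For 2-CNF formulas their running time is polynomial in $1/p$, while for larger widths the constants are enormous.
They also showed that Majority-SAT is \cNP-hard for 3-CNF formulas, and \cPP-complete for 4-CNF formulas, once a single clause of unbounded width is allowed.
The variant with a strict inequality behaves differently and we do not consider it.

Tantau~\cite{tantau} explained the tractability by proving that the \emph{spectral gap}
\[
\gap_k(p) := \inf\{\,p-\Pr[F] \;:\; F \text{ has width at most } k \text{ and } \Pr[F]<p\,\}
\]
is positive for all $k$ and all $p\in(0,1]$.
An additive approximation with error below half the gap then decides the problem.
He also proved a Threshold Locality Theorem: if $\Pr[F]<p$, then this already holds for a subformula whose size depends only on $k$ and $p$.
He points out that the reciprocals of the gaps govern the constants in the approximation-based algorithms, that only lower bounds on the gaps are available, and that no way of computing them is known.

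These results leave open where between constant and unbounded width Majority-SAT becomes hard, how small the gaps really are, and whether the huge constants are necessary.
We are not aware of an earlier hardness result for formulas in which all clauses have very slowly growing width.
The classical reduction~\cite{gill,simon} combines the input with an auxiliary formula that has a prescribed number of solutions, and Akmal and Williams observe that narrow formulas with the required numbers of solutions do not exist in general.
Subexponential algorithms for \#$k$-SAT have been announced recently (see the account in~\cite{kozma}). We do not use them, and they do not conflict with our lower bounds, which assume only $\cP\neq\cPP$.

\subsection{Our results}

Let $A_2(x):=2^x$ and $A_{k+1}(x):=A_k^{(x)}(1)$, where $f^{(r)}$ is the $r$-fold iterate of $f$. Thus $A_3$ is the tower function.
Let $\Ack(k):=A_k(k)$ and $\alpha(n):=\min\{k\geq 2 : \Ack(k)\geq n\}$.

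In Section~\ref{sec:algorithms} we give an algorithm that decides $\Pr[F]\geq p$ for width $k$ and denominator at most $2^b$ in polynomial time multiplied by $A_k(O(k2^kb))$. For $p=1/2$ and $k\geq 12$ we reduce this factor to $\Ack(k)$.
The principle of passing to cores and comparing the error with a gap is due to Akmal and Williams.
Our contribution in this section is an organization of the search whose cost can be counted tightly.

In Section~\ref{sec:lower} we prove matching lower bounds.
We construct narrow formulas whose probability falls just short of a power of two (Theorem~\ref{thm:gaps}). Together with the algorithms they show that
\[
2^{-\Ack(k)} \;\leq\; \gap_k(1/2) \;\leq\; 2^{-\Ack(k-1)} \qquad \text{for all } k\geq 12,
\]
and that for every fixed $k\geq 2$ the smallest gap below a threshold with denominator at most $2^b$ is $2^{-A_k(\Theta(b))}$.
These formulas also serve as the auxiliary formulas of a reduction.
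This gives our main result, Theorem~\ref{thm:main}: Majority-SAT is in \cP\ for width at most $\alpha(n)-1$ and \cPP-complete for width at most $\alpha(n)+1$.
Unless $\cP=\cPP$, it cannot be solved in polynomial time multiplied by a primitive recursive function of the width.
This may be compared with the non-elementary lower bounds of Frick and Grohe~\cite{frickgrohe} for model checking.

In Theorem~\ref{thm:fixed} we prove the corresponding statement for fixed width.
For example, the problem for 3-CNF formulas is \cPP-complete already for thresholds $p\geq 2^{-\log^* n}$.
So the polynomial dependence on $1/p$ that holds for width 2 does not extend to width 3, and neither does any elementary dependence, unless $\cP=\cPP$.

\subsection{Notation}

A \emph{clause} is a set of literals over distinct variables, and a \emph{formula} is a finite set of clauses.
The negation of $x$ is $\bar x$, and $\square$ is the empty clause, which no assignment satisfies.
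The \emph{width} of a formula is the largest size of a clause in it, and a \emph{$(\leq k)$-CNF} is a formula of width at most $k$.
We write $\vbl(F)$ for the set of variables occurring in $F$, $|F|$ for its number of clauses and $\|F\|$ for the length of its encoding.
The polynomials denoted by $\poly(\cdot)$ never depend on $k$ or $p$.
Hardness refers to polynomial time many-one reductions, and logarithms are binary.

We use the following standard facts, for integers $k\geq 2$ and $r,x\geq 0$.
The value $A_k(x)$ is strictly increasing in $x$, nondecreasing in $k$ and at least $2^x$, and $A_k(1)=2$. Moreover,
\begin{equation}
\label{eqn:ack}
A_k^{(r)}(x)\;\leq\; A_k^{(r)}(A_{k+1}(x)) \;=\; A_{k+1}(x+r).
\end{equation}
The function $\Ack$ eventually exceeds every primitive recursive function.
We let $\alpha_k(n):=\min\{a\geq 1 : A_k(a)\geq n\}$, so that $\alpha_3$ is the iterated logarithm $\log^*$.
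Both $\alpha(n)$ and $\alpha_k(n)$ can be computed in time polynomial in $n$.

\section{Deterministic algorithms and maximal disjoint sets}
\label{sec:algorithms}

In this section $F$ is a $(\leq k)$-CNF with $k\geq 2$, and $p\in(0,1]$ is a rational number with denominator at most $2^b$, where $b\geq 1$.
The algorithm approximates $\Pr[F]$ by a sum of few powers of two.
Such a sum cannot lie just below $p$.

\begin{lemma}
\label{lem:powers}
If $\sigma<p$ is a sum of at most $N$ numbers from $\{1,\frac12,\frac14,\ldots\}$, then $p-\sigma\geq 2^{-(N+1)(b+1)}$.
\end{lemma}

\begin{proof}
After merging equal terms we have $\sigma=2^{-j_1}+\dots+2^{-j_r}$ with $r\leq N$ and $0<j_1<\dots<j_r$.
Put $j_0:=0$ and $j_{r+1}:=\infty$, and let $i\geq 0$ be the least index with $j_{i+1}\geq j_i+b+2$.
Then $j_i\leq N(b+1)$.
The number $p-(2^{-j_1}+\dots+2^{-j_i})$ is positive and has denominator at most $2^{b+j_i}$, so it is at least $2^{-b-j_i}$.
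The remaining terms of $\sigma$ add up to at most $2^{1-j_{i+1}}\leq 2^{-b-j_i-1}$.
Hence $p-\sigma\geq 2^{-j_i-b-1}\geq 2^{-(N+1)(b+1)}$.
\end{proof}

For a clause $C$, not necessarily in $F$, let $M_C$ be a greedily chosen maximal set of pairwise variable disjoint clauses in $\{D\setminus C : D\in F,\ C\subsetneq D\}$.
No variable of $C$ occurs in $M_C$.
The dichotomy from the introduction takes the following form.

\begin{lemma}
\label{lem:dichotomy}
\begin{enumerate}
\item[(a)] A random assignment satisfies $F$ and falsifies $C$ with probability at most $2^{-|M_C|/2^k}$.
\item[(b)] Every $D\in F$ with $C\subsetneq D$ contains $C\cup\{u\}$ for some literal $u$ over $\vbl(M_C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An assignment as in (a) satisfies all clauses of $M_C$.
These are satisfied independently, each with probability at most $1-2^{-k}\leq 2^{-1/2^k}$.
For (b), the nonempty clause $D\setminus C$ contains a variable of $M_C$ by maximality.
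\end{proof}

We grow a rooted tree in which each node of depth $d$ is labeled by a clause of size $d$.
To \emph{expand} a node with label $C$ means to give it one child with label $C\cup\{u\}$ for each of the at most $2k|M_C|$ literals $u$ over $\vbl(M_C)$.
A node is \emph{open} if it has depth at most $k-2$ and has not been expanded.
When the tree has $t$ nodes, an open node with label $C$ is \emph{light} if $|M_C|<2^k(b+2)2^t$.
The algorithm is as follows.

\begin{enumerate}
\item Start with a single node labeled $\square$.
\item While there is a light node, expand one.
\item Let $F'$ consist of the labels of the open nodes and of those clauses of $F$ that contain no such label. Let $J$ be the set of variables that occur in the labels of the tree.
\item Compute $\Pr[F']$ by going through all assignments to $J$. Accept if $\Pr[F']\geq p$ and reject otherwise.
\end{enumerate}

The loop terminates because the depth is at most $k-1$ and each node has finitely many children.

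\begin{lemma}
\label{lem:correct}
Suppose that the final tree has $t$ nodes.
Then every assignment to $J$ reduces $F'$ to a $(\leq 1)$-CNF.
If the algorithm accepts then $\Pr[F]\geq p$, and if it rejects then $\Pr[F]\leq p-2^{-(b+1)2^t-1}$.
\end{lemma}

\begin{proof}
Let $D\in F$ contain no label of an open node.
By Lemma~\ref{lem:dichotomy}(b) we can walk down from the root through nodes whose labels are contained in $D$, until we reach a node with label $D$ or a node that has not been expanded.
In the second case the node is not open, so it has depth $k-1$.
In both cases $D$ has at most one variable outside $J$. This proves the first claim.

Each node other than the root adds at most one variable to $J$, so $|J|\leq t-1$.
The probability of a $(\leq 1)$-CNF is zero or a power of two.
Hence $\Pr[F']$ is a sum of at most $2^{t-1}$ powers of two.

Every clause of $F$ contains a clause of $F'$, so $\Pr[F]\geq\Pr[F']$, and accepting is correct.
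If the algorithm rejects, then $\Pr[F']\leq p-2^{-(b+1)2^t}$ by Lemma~\ref{lem:powers}.
An assignment that satisfies $F$ but not $F'$ falsifies the label of an open node.
As no open node is light, Lemma~\ref{lem:dichotomy}(a) gives
\[
\Pr[F]-\Pr[F']\;\leq\; t\cdot 2^{-(b+2)2^t}\;\leq\; 2^{-(b+1)2^t-1}. \qedhere
\]
\end{proof}

It remains to bound the tree.
Let $K:=4k2^k(b+2)$, so that $K\geq 96$, and call $s:=\max\{t,K\}$ the \emph{size} of a tree with $t$ nodes.
An expansion adds fewer than $\frac{K}{2}2^t$ nodes.
Therefore the size is still $K$ after the expansion of the root, and any expansion takes size $s$ to size at most $s2^s\leq 4^s$.

If the final size is $s$, then $(b+1)2^t+1\leq 4^s$.
Each set $M_C$ is computed once, and the last step handles fewer than $2^s$ formulas of width at most one.
By Lemma~\ref{lem:correct} we conclude that
\begin{equation}
\label{eqn:cost}
\text{the running time is } O(4^s\,\poly(\|F\|)), \text{ and rejection implies } \Pr[F]\leq p-2^{-4^s}.
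\end{equation}

\begin{lemma}
\label{lem:growth}
Let $0\leq h\leq k-2$.
A sequence of consecutive expansions, all at depth at least $k-1-h$, takes a tree of size $s$ to a tree of size at most $A_{h+2}(5s)$.
\end{lemma}

\begin{proof}
We use induction on $h$. For $h=0$ the sequence is empty.
Let $h\geq 1$ and $B:=A_{h+1}$, and call an expansion \emph{major} if it takes place at depth exactly $k-1-h$.
The sequence creates no node of that depth, so it contains at most $s$ major expansions.
The induction hypothesis applies to the stretches before, between and after them.
Starting from size $x\geq 96$, one stretch leads to size at most
\begin{equation}
\label{eqn:stretch}
B(5x)\leq B(2^x)\leq B^{(2)}(x),
\end{equation}
and one expansion followed by one stretch leads to size at most
\begin{equation}
\label{eqn:major}
B(5\cdot 4^x)\leq B\bigl(2^{2^x}\bigr)\leq B^{(3)}(x).
\end{equation}
By~\eqref{eqn:ack} the final size is at most $B^{(3s+2)}(s)\leq A_{h+2}(4s+2)\leq A_{h+2}(5s)$.
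\end{proof}

\begin{theorem}
\label{thm:algorithm}
Let $k\geq 2$ and $b\geq 1$, let $p\in(0,1]$ have denominator at most $2^b$, and let $R:=A_k(24k2^k(b+2))$.
For a $(\leq k)$-CNF $F$ one can decide whether $\Pr[F]\geq p$ in deterministic time $O(R\cdot\poly(\|F\|))$.
Moreover, $\gap_k(p)\geq 2^{-R}$.
\end{theorem}

\begin{proof}
We have $R=A_k(6K)$, and by~\eqref{eqn:cost} it suffices to show that the final size $s$ satisfies $4^s\leq R$.
If $k=2$, only the root can be expanded, so $4^s=4^K\leq R$.
If $k\geq 3$, all expansions after the first take place at depth at least $1$.
Lemma~\ref{lem:growth} with $h=k-2$ gives $s\leq A_k(5K)$, and so
$4^s\leq A_{k-1}^{(2)}(A_k(5K))=A_k(5K+2)\leq R$.
\end{proof}

\subsection{The threshold one half}

The bound of Theorem~\ref{thm:algorithm} is dominated by the number of expansions at depth $1$.
For $p=1/2$ all but one of these can be carried out at the start, while the tree is still small.

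\begin{theorem}
\label{thm:half}
Let $k\geq 12$.
For a $(\leq k)$-CNF $F$ one can decide whether $\Pr[F]\geq 1/2$ in deterministic time $O(\Ack(k)\cdot\poly(\|F\|))$.
Moreover, $\gap_k(1/2)\geq 2^{-\Ack(k)}$.
\end{theorem}

\begin{proof}
We run the algorithm with $b=1$ and $K=12k2^k$.
If the root is expanded, we next expand every node of depth $1$ whose label $C$ has $|M_C|<2^{k+2}$.
All these nodes are light and each gets fewer than $K$ children, so the size is now at most $K^2$.

Suppose that two nodes of depth $1$ are still open, with labels $\{u\}$ and $\{v\}$.
The distinct literals $u$ and $v$ are both true with probability at most $1/4$.
Lemma~\ref{lem:dichotomy}(a) then gives $\Pr[F]\leq \frac14+2\cdot 2^{-4}=\frac38$, and we reject at once.

Otherwise we let the algorithm continue.
At most one of the remaining expansions takes place at depth $1$, and Lemma~\ref{lem:growth} with $h=k-3$ applies to the stretches before and after it.
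With $B:=A_{k-1}$, the estimates~\eqref{eqn:stretch} and~\eqref{eqn:major} bound the final size by $s\leq B^{(5)}(K^2)$.
For $k\geq 12$ we have $K^2\leq A_3(k-7)\leq A_k(k-7)$, as $A_3(5)=2^{65536}$.
Hence
\[
4^s\leq B^{(7)}(K^2)\leq B^{(7)}(A_k(k-7))=A_k(k),
\]
and the theorem follows from~\eqref{eqn:cost}.
\end{proof}

\section{Lower bounds for spectral gaps and for Majority-SAT}
\label{sec:lower}

We now construct formulas with probability exactly $2^{-a}-2^{-m}$, where $m$ is much larger than $a$.
We first do this for width 2, where $m$ is exponential in $a$.
We then show that one more literal per clause allows us to iterate a construction, which moves us one level up in the Ackermann hierarchy.
Finally we use the missing probability $2^{-m}$ to hold a hard instance.

\subsection{A warm-up construction for 2-CNF formulas}

A \emph{monotone $i$-star} is a formula $\{\{x,w_1\},\ldots,\{x,w_i\}\}$ on $i+1$ distinct variables.
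Its probability is $\frac12(1+2^{-i})$.
In~\cite{cnw} independent stars of constant size are used to shrink a sampling pool.
We let their sizes double instead, so that the product of their probabilities telescopes.

\begin{lemma}
\label{lem:stars}
For integers $a\geq 0$ and $0\leq h\leq a+1$ there is a $(\leq 2)$-CNF with at most $a+2^h$ clauses and probability $2^{-a}-2^{-(a+2^h)}$.
\end{lemma}

\begin{proof}
Take a monotone $2^i$-star for each $i=0,\ldots,h-1$, together with $a+1-h$ unit clauses, all on disjoint sets of variables.
This gives $2^h+a-h$ clauses, and the probability is
\[
2^{-(a+1-h)}\prod_{i=0}^{h-1}\frac{1+2^{-2^i}}{2}\;=\;2^{-a-1}\cdot\frac{1-2^{-2^h}}{1-\frac12}\;=\;2^{-a}\bigl(1-2^{-2^h}\bigr). \qedhere
\]
\end{proof}

With $h=a+1$ the formula misses $2^{-a}$ by exactly $2^{-m}$ for $m=a+2^{a+1}$.
This deficit is again a power of two, so we can fill most of it with a second formula of the same kind, and continue in this way.
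Starting from $a=0$ we obtain four $(\leq 2)$-CNF formulas with probabilities
\[
1-2^{-2},\qquad 2^{-2}-2^{-10},\qquad 2^{-10}-2^{-2058},\qquad 2^{-2058}-2^{-(2058+2^{2059})}.
\]
Their sum is less than $1$ by an extremely small amount.
What we need is a way to add probabilities within a single narrow formula.

\subsection{A recursive construction for larger widths}

Given formulas $G_1,\ldots,G_r$ and new variables $y_1,\ldots,y_r$, let
\[
\Sel(G_1,\ldots,G_r):=\bigl\{\{\bar y_i,\bar y_j\} : i<j\bigr\}\;\cup\;\bigl\{D\cup\{\bar y_i\} : 1\leq i\leq r,\ D\in G_i\bigr\}.
\]
If the $G_i$ have width at most $k$, where $k\geq 1$, this formula has width at most $k+1$.
It is satisfied exactly if all $y_i$ are false, or a single $y_i$ is true and $G_i$ is satisfied. Thus
\begin{equation}
\label{eqn:sel}
\Pr[\Sel(G_1,\ldots,G_r)]=2^{-r}\Bigl(1+\sum_{i=1}^r\Pr[G_i]\Bigr).
\end{equation}

For the reduction we must be able to stop the construction while it still has polynomial size.
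This is the role of the parameter $T$ in the next lemma.

\begin{lemma}
\label{lem:fill}
Let $k\geq 2$ and $T\geq 1$ be integers.
\begin{enumerate}
\item[(a)] For every integer $0\leq a<T$ there are a $(\leq k)$-CNF $G$ and an integer $m>a$ with
\[
\Pr[G]=2^{-a}-2^{-m},\qquad \min\{T,A_k(a+1)\}\leq m\leq kT,\qquad |G|\leq m^3-a^3 .
\]
\item[(b)] For every integer $r\geq 1$ there are $(\leq k)$-CNF formulas $G_1,\ldots,G_r$ and an integer $m$ with
\[
\sum_{i=1}^r\Pr[G_i]=1-2^{-m},\qquad \min\{T,A_{k+1}(r)\}\leq m\leq kT,\qquad \sum_{i=1}^r|G_i|\leq m^3+r .
\]
\end{enumerate}
The formulas and the number $m$ can be computed in time polynomial in $k$, $T$ and, in (b), $r$.
\end{lemma}

\begin{proof}
We first prove (a) for $k=2$.
Let $h:=\min\{a+1,\lceil\log(T-a)\rceil\}$ and take the formula of Lemma~\ref{lem:stars}, so that $m=a+2^h$.
Then $m\leq a+2(T-a)\leq 2T$.
We have $m\geq T$ if $h=\lceil\log(T-a)\rceil$, and $m\geq A_2(a+1)$ if $h=a+1$.
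The number of clauses is at most $m\leq m^3-(m-1)^3\leq m^3-a^3$.

Next we show that (a) for width $k$ implies (b) for width $k$.
Let $a_0:=0$ and go through $i=1,\ldots,r$.
If $a_{i-1}<T$, apply (a) with $a=a_{i-1}$ and call the resulting formula and integer $G_i$ and $a_i$.
Otherwise let $G_i:=\{\square\}$ and $a_i:=a_{i-1}$.
In both cases
\[
\Pr[G_i]=2^{-a_{i-1}}-2^{-a_i}\qquad\text{and}\qquad |G_i|\leq a_i^3-a_{i-1}^3+1 .
\]
With $m:=a_r\leq kT$ both sums telescope as required.
It remains to check that $a_i\geq\min\{T,A_{k+1}(i)\}$ for all $i\geq 1$.
For $i=1$ this holds because $A_k(1)=A_{k+1}(1)$.
For $i\geq 2$ it is clear if $a_{i-1}\geq T$.
Otherwise $a_{i-1}\geq A_{k+1}(i-1)$ by induction, and so
\[
a_i\geq\min\{T,A_k(A_{k+1}(i-1))\}=\min\{T,A_{k+1}(i)\}.
\]

Finally we show that (b) for width $k$ implies (a) for width $k+1$.
Apply (b) with $r:=a+1\leq T$ to get $G_1,\ldots,G_r$ and an integer $m'$.
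Let $G:=\Sel(G_1,\ldots,G_r)$ and $m:=m'+r$.
By~\eqref{eqn:sel},
\[
\Pr[G]=2^{-r}\bigl(2-2^{-m'}\bigr)=2^{-a}-2^{-m}.
\]
Also $m>a$ and $\min\{T,A_{k+1}(a+1)\}\leq m\leq (k+1)T$, and
\[
|G|\leq m'^3+r+\binom r2\leq m'^3+r^3-(r-1)^3\leq m^3-a^3 .
\]

These estimates count all clauses that the recursion generates.
The recursion has depth $O(k)$ and every call contributes at least one clause, so it runs in polynomial time.
\end{proof}

To move from a small threshold to the threshold $1/2$ we spend one more literal per clause, as in the classical reduction.
For a $(\leq \ell)$-CNF $G$ and new variables $z,x_1,\ldots,x_\ell$ let
\[
G^{\uparrow\ell}:=\bigl\{D\cup\{z\} : D\in G\bigr\}\cup\bigl\{\{\bar z,x_1,\ldots,x_\ell\}\bigr\}.
\]
This formula has width $\ell+1$, and conditioning on $z$ shows that
\begin{equation}
\label{eqn:lift}
\Pr[G^{\uparrow\ell}]-\tfrac12=\tfrac12\bigl(\Pr[G]-2^{-\ell}\bigr).
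\end{equation}

\begin{theorem}
\label{thm:gaps}
For $k\geq 2$ and $a\geq 1$ we have $\gap_k(2^{-a})\leq 2^{-A_k(a+1)}$.
For $k\geq 3$ we have $\gap_k(1/2)\leq 2^{-\Ack(k-1)}$.
\end{theorem}

\begin{proof}
The first bound is Lemma~\ref{lem:fill}(a) with $T=A_k(a+1)$.
For the second, let $\ell:=k-1$ and take in the same way a $(\leq\ell)$-CNF $G$ with $\Pr[G]=2^{-\ell}-2^{-m}$ and $m\geq A_\ell(\ell+1)\geq\Ack(\ell)$.
By~\eqref{eqn:lift} we have $\Pr[G^{\uparrow\ell}]=\frac12-2^{-m-1}$.
\end{proof}

Together with Theorems~\ref{thm:algorithm} and~\ref{thm:half} this proves the bounds on the gaps stated in the introduction.
The effect is already visible for small widths.
If $G$ is obtained by applying $\Sel$ to the four formulas of the warm-up, then $G^{\uparrow 3}$ has width 4 and shows that $\gap_4(1/2)<2^{-2^{2059}}$.

We record two consequences. The first is that the gaps can be computed, and the second is that the subformulas in Tantau's Threshold Locality Theorem must be of Ackermannian size.

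\begin{proposition}
\label{prop:local}
The number $\gap_k(p)$ is computable from $k\geq 2$ and a rational $p\in(0,1]$.
For every $k\geq 3$ there is a $(\leq k)$-CNF $F$ with $\Pr[F]<1/2$ such that every $F_0\subseteq F$ with $\Pr[F_0]<1/2$ has at least $\Ack(k-1)/k$ clauses.
\end{proposition}

\begin{proof}
Every $(\leq k)$-CNF with probability below $p$ contains an inclusion-minimal subformula $F_0$ with this property, and $F_0$ has at least the same probability.
By minimality, for each $D\in F_0$ the event that $D$ is the only falsified clause of $F_0$ has probability at least $\gap_k(p)$.
These events are disjoint, so $|F_0|\leq 2^R$ with $R$ as in Theorem~\ref{thm:algorithm}.
Up to renaming of variables, this leaves finitely many formulas to inspect.

For the second claim let $F$ be the formula $G^{\uparrow\ell}$ from the proof of Theorem~\ref{thm:gaps}.
If $F_0\subseteq F$ and $\Pr[F_0]<1/2$, then $0<\frac12-\Pr[F_0]\leq 2^{-\Ack(k-1)}$.
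This difference is a multiple of $2^{-|\vbl(F_0)|}$, so $F_0$ has at least $\Ack(k-1)$ variables.
\end{proof}

\subsection{Hardness of Majority-SAT}

We reduce from a threshold problem with an exponentially small threshold.
Such problems are known to be \cPP-complete for 3-CNF formulas~\cite{bdk}.
We need width 2, which follows by the standard technique of amplifying the largest independent sets of a graph.

\begin{lemma}
\label{lem:base}
It is \cPP-hard to decide, given a $(\leq 2)$-CNF $H$ and an integer $j$ with $5\leq j\leq|\vbl(H)|$, whether $\Pr[H]\geq 2^{-j}$.
\end{lemma}

\begin{proof}
Take an instance of Majority-SAT on $\nu\geq 1$ variables.
The usual parsimonious transformation gives a $(\leq 3)$-CNF $E$ without empty clauses, on a superset of these variables, with the same number $N$ of solutions.
We have to decide whether $N\geq 2^{\nu-1}$.

Form a graph with one vertex for each variable of $E$ and each of its two values, and one vertex for each clause of $E$ and each assignment to its variables that satisfies it.
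Join two vertices if they give different values to some variable.
Let $q$ be the number of vertices and $c$ the number of variables plus the number of clauses of $E$, so that $q\geq c\geq\nu$.
The vertex set is partitioned into $c$ cliques, one per variable and one per clause.
Hence independent sets have size at most $c$, and those of size $c$ correspond bijectively to the solutions of $E$.

The formula $H$ has a variable $x_v$ for each vertex $v$, a clause $\{\bar x_u,\bar x_v\}$ for each edge $uv$, and for each $v$ a monotone $(q+1)$-star with center $x_v$ and new leaves.
In a solution of $H$ the true variables $x_v$ form an independent set $I$, and each such $I$ arises from exactly $2^{(q+1)|I|}$ solutions.
The sets of size less than $c$ contribute at most $2^q2^{(q+1)(c-1)}<2^{(q+1)c}$ solutions in total.
So $H$ has at least $2^{(q+1)c+\nu-1}$ solutions if and only if $N\geq 2^{\nu-1}$.

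As $H$ has $q(q+2)$ variables, we take $j:=q(q+2)-(q+1)c-\nu+1$, which lies between $1$ and $|\vbl(H)|$.
To ensure $j\geq 5$, add four unit clauses on new variables and increase $j$ by four.
\end{proof}

\begin{lemma}
\label{lem:embed}
Let $(H,j)$ be as in Lemma~\ref{lem:base}, and let $k\geq 3$ and $a\geq 1$ satisfy $j\leq A_k(a)$.
In time polynomial in $\|H\|$, $k$ and $a$ one can construct a $(\leq k)$-CNF $F$ with at least $j$ variables such that $\Pr[F]\geq 2^{-a}$ if and only if $\Pr[H]\geq 2^{-j}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:fill}(b) with width $k-1$, $r=a$ and $T=j$.
This yields $(\leq k-1)$-CNF formulas $G_1,\ldots,G_a$ whose probabilities add up to $1-2^{-m}$, where $j\leq m\leq kj$.
Let $H'$ be $H$ together with $m-j$ unit clauses on new variables, and let $F:=\Sel(G_1,\ldots,G_a,H')$.
Then $F$ has width at most $k$ and contains all variables of $H$. By~\eqref{eqn:sel},
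\[
\Pr[F]=2^{-a-1}\bigl(2-2^{-m}+2^{j-m}\Pr[H]\bigr)=2^{-a}+2^{-a-1-m}\bigl(2^j\Pr[H]-1\bigr). \qedhere
\]
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
Consider Majority-SAT for formulas $F$ on $n$ variables.
\begin{enumerate}
\item[(a)] Restricted to width at most $\alpha(n)-1$, the problem is in \cP.
\item[(b)] Restricted to width at most $\alpha(n)+1$, the problem is \cPP-complete.
\item[(c)] If the problem can be solved in time $f(k)\cdot\poly(\|F\|)$, where $k$ is the width of $F$ and $f$ is primitive recursive, then $\cP=\cPP$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), apply Theorem~\ref{thm:half} with $k:=\max\{12,\alpha(n)-1\}$.
By the definition of $\alpha$ we have $\Ack(k)\leq\max\{\Ack(12),n\}$, so the running time is polynomial.

The problem in (b) is in \cPP\ because the bound on the width can be checked in polynomial time.
For hardness let $(H,j)$ be as in Lemma~\ref{lem:base} and let $\ell:=\alpha(j)$.
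Since $j>4=\Ack(2)$, we have $\ell\geq 3$, and also $j\leq A_\ell(\ell)$.
Lemma~\ref{lem:embed} with $k=a=\ell$ gives in polynomial time a $(\leq\ell)$-CNF $G$ such that $\Pr[G]\geq 2^{-\ell}$ if and only if $\Pr[H]\geq 2^{-j}$.
By~\eqref{eqn:lift} this is equivalent to $\Pr[G^{\uparrow\ell}]\geq 1/2$.
The formula $G^{\uparrow\ell}$ has $n\geq j$ variables and width $\ell+1\leq\alpha(n)+1$.

For (c) we use the same reduction.
For all sufficiently large $\ell$ we have $f(\ell+1)\leq\Ack(\ell-1)<j$.
The assumed algorithm therefore decides $G^{\uparrow\ell}$ in time polynomial in $\|H\|$.
\end{proof}

\subsection{Fixed width and small thresholds}

The same two ingredients determine how small the threshold may become when the width is constant.

\begin{theorem}
\label{thm:fixed}
Fix $k\geq 3$, and consider the problem of deciding $\Pr[F]\geq p$, given a $(\leq k)$-CNF $F$ on $n$ variables and a rational $p\in(0,1]$.
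\begin{enumerate}
\item[(a)] Restricted to denominators at most $2^b$ with $1\leq b<\alpha_k(n)/(72k2^k)$, the problem is in \cP.
\item[(b)] Restricted to $p=2^{-a}$ with $1\leq a\leq\alpha_k(n)$, the problem is \cPP-complete.
\item[(c)] If the problem can be solved for all $p=2^{-a}$ with $a\geq 1$ in time $O(A_k(a-1)\cdot\poly(\|F\|))$, then $\cP=\cPP$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (a) we have $24k2^k(b+2)\leq 72k2^kb<\alpha_k(n)$, so the factor $R$ in Theorem~\ref{thm:algorithm} is less than $n$.
Membership in \cPP\ in (b) is standard.
For hardness, apply Lemma~\ref{lem:embed} to $(H,j)$ with $a:=\alpha_k(j)$.
The resulting formula has $n\geq j$ variables, so $a\leq\alpha_k(n)$.
In this reduction $A_k(a-1)<j$, which also proves (c).
\end{proof}

The reduction does not apply to $k=2$, because $\Sel$ adds a literal to the clauses of $H$.
This agrees with Theorem~\ref{thm:algorithm}, whose factor $R$ is polynomial in the denominator of $p$ when $k=2$.

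\section{Conclusion}
\label{sec:conclusion}

Repeatedly branching on maximal disjoint sets of clauses decides threshold questions at an Ackermannian cost, and nested families of stars show that this cost is unavoidable unless $\cP=\cPP$.
Theorem~\ref{thm:main} covers every width except $\alpha(n)$ itself.

For fixed $k$ our upper and lower bounds differ by a constant factor in the argument of $A_k$, and it would be interesting to find the right constant.
For instance, is the smallest gap of 3-CNF formulas below a threshold with denominator at most $2^b$ the reciprocal of a tower of height $(1+o(1))b$?

\end{document}
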